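\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
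\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cg}{cov.gon}

\title{On the homology of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the complex Cremona group of rank $n\ge4$ retracts onto a free abelian group of rank continuum. Its integral homology therefore has a free direct summand of that rank in every positive degree. For all $n\ge3$ we extend powers of tame symbols to central extensions of the Cremona group, and obtain such summands in every positive even degree. In rank $2$ we compute the rational homology over $\overline{\FF}_p$ in all degrees: it is nonzero exactly in degrees $0$, $6$ and $8$. We also show that the complex plane Cremona group has trivial Schur multiplier, which corrects a computation of He.
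\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History of the homology of Cremona groups}

Let $\Cr_n(k)=\Bir(\PP^n_k)$, regarded as a discrete group. Most of what is known about its homology concerns degree $1$. The theorem of Noether and Castelnuovo implies that $H_1(\Cr_2(\CC),\ZZ)=0$. Blanc, Lamy and Zimmermann discovered that higher rank is different.

\begin{theorem*}[\cite{BLZ}]
For $n\ge3$, the group $\Cr_n(\CC)$ surjects onto a direct sum of uncountably many copies of $\ZZ/2$.
\end{theorem*}

Their proof combines the relations among Sarkisov links with the boundedness of Fano varieties. Blanc and Yasinsky adapted it to del Pezzo fibrations \cite{BY}. Lin and Shinder then found surjections onto $\ZZ$ for $n\ge4$ by a motivic method \cite{LS}. Blanc, Schneider and Yasinsky went further.

\begin{theorem*}[\cite{BSY}]
For $n\ge4$, the group $\Cr_n(\CC)$ surjects onto a free group of rank continuum.
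\end{theorem*}

Szymik showed that homological stability fails for the Cremona groups \cite{Sz}. The size of the higher homology groups remained unclear. A free retract contributes nothing in degree $\ge2$, and an elementary abelian $2$-group contributes only $2$-torsion. To our knowledge, no nonzero homomorphism $H_i(\Cr_n(\CC),\ZZ)\to\ZZ$ with $i\ge2$ has appeared in the literature.

\subsection{A program of Shokurov and He}

Shokurov proposed that higher relations among Mori fibre spaces should be governed by relative terminal Fano varieties, which he called \emph{central models}. Yang He confirmed this in \cite{He}: central models index the cells of a contractible complex on which the birational automorphism group acts. The resulting spectral sequence was put forward as a way to compute the homology of that group, and was applied to $H_2(\Cr_2(\CC),\ZZ)$.

As He explains, two obstacles remain. Central models are not classified in dimension $\ge3$, and the homology of their automorphism groups is poorly understood even for surfaces. We get around the first by isolating parts of the complex that can be analysed without any classification. The second disappears, with rational coefficients, for surfaces over $\overline{\FF}_p$.

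\subsection{Main results}

We write $\cc$ for the cardinality of the continuum and $A^{(I)}$ for the direct sum of copies of $A$ indexed by $I$.

\begin{theorem}[Abelian retracts]\label{thm:retract}
For $n\ge4$ there is a split surjection $\Cr_n(\CC)\to\ZZ^{(\cc)}$. In particular, $\ZZ^{(\cc)}$ is a direct summand of $H_i(\Cr_n(\CC),\ZZ)$ for every $i\ge1$.
\end{theorem}

The new point is the splitting, that is, the independent classes in the abelianization are represented by commuting transformations.

\begin{theorem}[Classes from tame symbols]\label{thm:tame}
For $n\ge3$ and every even $i\ge2$, the group $H_i(\Cr_n(\CC),\ZZ)$ has a direct summand isomorphic to $\ZZ^{(\cc)}\oplus(\CC^*)^{(\cc)}$.
\end{theorem}

These theorems determine all Betti numbers of $\Cr_n(\CC)$ for $n\ge4$, with coefficients in any field.

\begin{corollary}
Let $n\ge3$.
\begin{enumerate}
\item Let $\Lambda$ be a field and $i\ge1$, with $i$ even if $n=3$. Then $\dim_\Lambda H_i(\Cr_n(\CC),\Lambda)=\cc$.
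\item Every abelian group of cardinality at most $\cc$ is both a subgroup and a quotient of the Schur multiplier $H_2(\Cr_n(\CC),\ZZ)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the upper bound holds because $\Cr_n(\CC)$ has cardinality $\cc$, and the lower bound follows from the universal coefficient theorem. A group as in (2) embeds in $(\CC^*)^{(\cc)}\cong(\QQ\oplus\QQ/\ZZ)^{(\cc)}$ and is a quotient of $\ZZ^{(\cc)}$.
\end{proof}

We turn to the plane. As in \cite{He}, a del Pezzo surface $S$ is called \emph{orientable} if all its automorphisms have determinant $1$ on $\Pic(S)$.

\begin{theorem}[The rational homology in rank $2$]\label{thm:Fp}
Let $k=\overline{\FF}_p$, where $p$ is any prime. Then
\[
\dim_\QQ H_i(\Cr_2(k),\QQ)=
\begin{cases}
1&i=0,\\
\aleph_0&i=6,8,\\
0&\text{otherwise.}
\end{cases}
\]
More precisely, let $C_i$ be the $\QQ$-vector space with a basis indexed by the isomorphism classes of orientable del Pezzo surfaces of degree $9-i$. Then $H_8(\Cr_2(k),\QQ)\cong C_8$, and there is an exact sequence
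\[
0\to H_6(\Cr_2(k),\QQ)\to C_6\xrightarrow{\ \partial\ }C_5\to0,
\]
where $\partial$ sends a cubic surface to the signed sum of the contractions of its $27$ lines.
\end{theorem}

\begin{proposition}\label{prop:plane}
\leavevmode
\begin{enumerate}
\item The free abelian group on the isomorphism classes of orientable complex del Pezzo surfaces of degree $1$ is a direct summand of $H_8(\Cr_2(\CC),\ZZ)$.
\item $H_2(\Cr_2(\CC),\ZZ)=0$.
\end{enumerate}
\end{proposition}

Part (2) disagrees with the value $\ZZ/2$ stated in \cite{He}. We locate the discrepancy in Section~\ref{sec:schur}. It does not affect the contractibility theorem of that paper.

We do not determine the integral groups in Theorems~\ref{thm:retract} and~\ref{thm:tame} completely, and we obtain nothing in odd degrees for $n=3$.

\subsection{Outline of the article and sketch of the proof}

Section~\ref{sec:prelim} collects the results from birational geometry that we quote.

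In Section~\ref{sec:large} we show that a central model with a reducible fibre over a divisor of large covering gonality lies under no model with a smaller base. The idea comes from \cite[Section 5]{BLZ}, where it is applied to links of conic bundles. We need it for arbitrary rank and fibre dimension. We deduce an extension theorem, which turns a cocycle on the stabilizer of one fibration into a cocycle on the whole Cremona group.

In Section~\ref{sec:constr} we construct two inputs for this theorem. The first is a fibration of $\PP^n$ whose generic fibre is a superrigid sextic del Pezzo surface. The birational group of this surface is the group of rational points of a torus. The second is the family of Bruhat--Tits trees attached to the trivial $\PP^1$-bundle.

In Section~\ref{sec:proofs} we prove Theorems~\ref{thm:retract} and~\ref{thm:tame}. Orders of vanishing of points of the torus give the retraction. The action on the tangent lines at the nodes of reducible fibres gives a $2$-cocycle, and we take its cup powers.

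Section~\ref{sec:plane} treats the plane and is independent of Sections~\ref{sec:large}--\ref{sec:proofs}. We replace all conic bundles over one pencil by a single vertex, which leaves a complex of dimension $8$. Over $\overline{\FF}_p$ its stabilizers are rationally acyclic, and a count of points over finite fields shows that $\partial$ is surjective. The facts on topology and group homology that we use are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}
In Sections~\ref{sec:prelim}--\ref{sec:proofs} the ground field is $\CC$. We fix $n\ge3$ and put $L=\CC(\PP^n)$ and $G=\Cr_n(\CC)$. A \emph{model} of a field is a variety whose function field has been identified with it. Prime divisors are identified with their valuations, and a \emph{divisor of a field} is a prime divisor on some normal model. The group $G$ acts on all objects attached to $L$ by transport of structure.
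\end{convention}

\subsection{Central models}

\begin{definition}[Central models]
A \emph{central model} is a contraction $X\to Z$ of normal projective varieties such that $X$ is a terminal model of $L$, $\dim Z<n$, and $-K_X$ is ample over $Z$. Its \emph{base field} is $\CC(Z)\subset L$. We write $X'/Z'\preceq X/Z$ if every prime divisor of $X'$ is a prime divisor of $X$, and if $\CC(Z)\subseteq\CC(Z')$ with this inclusion induced by a morphism $Z'\to Z$. We denote the resulting $G$-poset by $\cP$, and often abbreviate $X/Z$ to $X$.
\end{definition}

Topological properties of a poset refer to its order complex.

\begin{theorem}[{\cite[Theorem 1.1]{He}}]\label{thm:He}
The poset $\cP$ is contractible. For $X_0/Z_0\in\cP$, so is the subposet of those $X/Z$ which admit a morphism $Z\to Z_0$ compatible with the embeddings of the base fields in $L$.
\end{theorem}

\begin{remark}
We only use that the first poset is simply connected and that the second is connected. These facts go back to the descriptions of the generators and relations of the Sarkisov program in \cite{HM13}, \cite{Ka} and \cite[Theorem 4.28]{BLZ}.
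\end{remark}

\subsection{Boundedness and rational curves}

\begin{theorem}[\cite{Bi}]\label{thm:BAB}
Fix $d$ and $\epsilon>0$. The normal projective varieties $V$ of dimension $d$ that carry a big boundary $\Delta$, with $(V,\Delta)$ $\epsilon$-lc and $K_V+\Delta\sim_\QQ0$, form a bounded family.
\end{theorem}

In particular, each such $V$ has a very ample divisor of bounded degree. Moreover, one integer $m$ makes $-mK_V$ very ample for all terminal Fano varieties $V$ of dimension $d$.

\begin{theorem}[{\cite[Theorem 1.2]{HM07}}]\label{thm:HM}
If $X/Z$ is a central model and $W\to X$ is a projective birational morphism, then all fibres of $W\to Z$ are rationally chain connected.
\end{theorem}

\subsection{Covering gonality}

\begin{definition}
For a variety $b$ of positive dimension, $\cg(b)$ is the least $c$ such that a very general point of $b$ lies on an irreducible curve whose normalization has gonality at most $c$.
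\end{definition}

This is a birational invariant, and it equals $1$ exactly when $b$ is uniruled. Curves in $b$ form countably many families. So $\cg(b)\le c$ as soon as the curves of gonality at most $c$ do not lie in a countable union of proper closed subsets.

\begin{lemma}\label{lem:hyp}
Let $m\ge2$ and $d\gg0$. There are smooth hypersurfaces $b_i\subset\PP^m$ of degree $d$, indexed by a set $I$ of cardinality $\cc$, which are pairwise non-birational and satisfy $\Bir(b_i)=1$ and $\cg(b_i)\ge d-m+1$.
\end{lemma}

\begin{proof}
The inequality is \cite[Theorem A]{BDELU}. The canonical classes are ample, so birational maps between such hypersurfaces are isomorphisms, and for large $d$ these are linear. A general hypersurface has no nontrivial linear automorphism \cite{MM}, and the space of projective equivalence classes has positive dimension.
\end{proof}

\section{Large divisors and the extension of cocycles}\label{sec:large}

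\subsection{Reducible fibres over large divisors}

\begin{lemma}\label{lem:uniruled}
Let $X/Z$ be a central model. Suppose that $X\to Z$ factors as a dominant rational map $X\dashrightarrow T$ followed by a morphism $T\to Z$, with $T$ normal and projective. Let $b\subset T$ be a prime divisor which is not uniruled and does not dominate $Z$. Then $\dim T=\dim Z$, and the image of $b$ is a divisor on $Z$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:HM} to a resolution of $X\dashrightarrow T$. It shows that the fibres of $T\to Z$ are connected and rationally chain connected. The divisor $b$ is a component of the preimage of its image in $Z$, and a general point $x\in b$ lies on no other component. If the fibre through $x$ had positive dimension, it would contain a rational curve through $x$, and this curve would lie in $b$. Hence that fibre is a point, which gives both assertions.
\end{proof}

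\begin{proposition}\label{prop:key}
There is an integer $N=N(n)\ge1$ with the following property. Let $X'/Z'\preceq X/Z$ be central models. Let $b\subset Z'$ be a prime divisor of positive dimension which is dominated by two distinct prime divisors $E,E'$ of $X'$. If $\cg(b)>N$, then $\CC(Z)=\CC(Z')$.
\end{proposition}

\begin{proof}
Base fields are algebraically closed in $L$. So we may assume that $\dim Z<\dim Z'$, and we must bound $\cg(b)$. By Lemma~\ref{lem:uniruled} we may also assume that $b$ dominates $Z$.

\emph{Step 1: contracting $E$.} Run an $E$-MMP over $Z'$ on a small $\QQ$-factorialization of $X'$. This variety is of Fano type over $Z'$, so by \cite{BCHM} we reach a model $X''$ on which the transform of $E$ is semi-ample over $Z'$. No divisor other than $E$ can be contracted.

Suppose that $E$ survives. Over a neighbourhood of the generic point of $b$, a section of $\mathcal O_{X''}(jE)$, $j>0$, is a rational function with poles only along $E$. It is regular on the generic fibre, so it belongs to $\CC(Z')$. It has no pole along $E'$, so it is regular at the generic point of $b$. Thus every section vanishes along $E$, contrary to semi-ampleness. Hence $E$ is contracted.

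\emph{Step 2: bounding $E$ on a general fibre.} Let $V$ and $V''$ be the fibres of $X$ and $X''$ over a general point $z\in Z$, and let $d\le n$ be their dimension. Then $V$ is a terminal Fano variety. The map $V\dashrightarrow V''$ is a birational contraction which contracts every component of $E\cap V$.

Choose $m=m(n)\ge2$ such that $H=-mK_V$ is very ample, and let $\Delta$ be $1/m$ times a general member of $|H|$. The pair $(V,\Delta)$ is $\frac12$-lc and $K_V+\Delta\sim_\QQ0$. Its transform on $V''$ is crepant to it and has big boundary. By Theorem~\ref{thm:BAB}, $V''$ has a very ample divisor $A$ with $A^d\le c_1(n)$. Adjunction on a general curve section gives
\[
-K_{V''}\cdot A^{d-1}\le(d-1)A^d+2.
\]
Put $s_j=H^j\cdot A^{d-j}$, computed on a common resolution. Then $s_0\ge1$, and $s_1=-mK_{V''}\cdot A^{d-1}\le c_2(n)$. The sequence $(s_j)$ is log-concave by the Khovanskii--Teissier inequalities, so $s_{d-1}\le c_2^{d-1}$.

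Compose $V\dashrightarrow V''$ with a finite linear projection $V''\to\PP^d$. The ramification divisor $R$ of this dominant rational map is effective and contains every contracted divisor. We have $R\sim K_V+(d+1)A_V$, where $A_V$ is the transform of a general member of $|A|$. Therefore
\[
R\cdot H^{d-1}\le(d+1)s_{d-1}\le N
\]
for some $N=N(n)$. So the $H$-degrees of the components of $E\cap V$ add up to at most $N$.

\emph{Step 3: covering $b$.} Each component of the fibre $b_z$ is dominated by a component of $E\cap V$. Suppose that $\dim b_z>0$. General linear curve sections of these components of $E\cap V$ have gonality at most $N$. Their images are curves of gonality at most $N$, and they cover a dense open subset of $b_z$. Hence $\cg(b)\le N$.

If $\dim b_z=0$, then $b\to Z$ is generically finite of degree at most $N$. The variety $Z$ is unirational of positive dimension. Pulling back rational curves from $Z$ gives $\cg(b)\le N$ again.
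\end{proof}

\begin{definition}[Large divisors, maximal base fields]
Let $K$ be the base field of a central model. A divisor $b$ of $K$ is \emph{large} if $\dim b>0$ and $\cg(b)>N(n)$. The field $K$ is \emph{maximal} if it is not strictly contained in another base field.

We write $\cP_K$ for the set of central models with base field $K$. We write $G_K\subset G$ for the stabilizer of $K$, and $G_K^0\subset G_K$ for the subgroup acting trivially on $K$.
\end{definition}

By Lemma~\ref{lem:uniruled}, a large divisor $b$ of $K$ is a divisor on the base of every $X\in\cP_K$. Hence the set $D_b(X)$ of prime divisors of $X$ dominating $b$ is finite and nonempty. Two properties will be used repeatedly.
\begin{itemize}
\item If $X'\preceq X$ in $\cP_K$, then $D_b(X')\subseteq D_b(X)$.
\item For any $X,X'\in\cP_K$, we have $D_b(X')=D_b(X)$ for all but finitely many large $b$. Indeed, a birational map has finitely many exceptional divisors.
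\end{itemize}

\subsection{The extension theorem}

\begin{theorem}[Extension of cocycles]\label{thm:ext}
Let $K$ be a maximal base field, $X_0\in\cP_K$, and $M$ a $G_K$-module. Let $h:\cP_K\to M$ satisfy:
\begin{enumerate}
\item[\rm(E1)] $h(gX')-h(gX)=g\bigl(h(X')-h(X)\bigr)$ for all $g\in G_K$ and $X,X'\in\cP_K$;
\item[\rm(E2)] $h(X')=h(X)$ whenever $D_b(X')=D_b(X)$ for all large divisors $b$.
\end{enumerate}
Then there is a $1$-cocycle $\gamma:G\to\Ind_{G_K}^GM$ such that
\[
\gamma(g)=1\otimes\bigl(h(gX_0)-h(X_0)\bigr)\qquad\text{for all }g\in G_K^0.
\]
\end{theorem}

\begin{proof}
Let $X'\preceq X$ in $\cP$. If $X$ has base field $gK$ for some $g\in G$, then so does $X'$, by maximality. In this case set
\[
c(X',X)=g\otimes\bigl(h(g^{-1}X')-h(g^{-1}X)\bigr).
\]
In all other cases set $c(X',X)=0$. By (E1), $c$ is well defined and $G$-equivariant.

We claim that $c(X'',X)=c(X'',X')+c(X',X)$ whenever $X''\preceq X'\preceq X$. This is clear if the base field of $X$ is in the orbit of $K$. Otherwise we must show that $c(X'',X')=0$. Suppose not. After translation by $G$ we may assume that $X',X''\in\cP_K$. By (E2), $D_b(X'')\subsetneq D_b(X')$ for some large $b$, so $D_b(X')$ has at least two elements. Proposition~\ref{prop:key} then shows that $X$ has base field $K$, a contradiction.

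Thus $c$ is a $1$-cocycle on the simply connected poset $\cP$. So there is a function $f:\cP\to\Ind_{G_K}^GM$ with $f(X_0)=0$ and $f(X')-f(X)=c(X',X)$ for $X'\preceq X$. Put $\gamma(g)=f(gX_0)$. By equivariance of $c$, the difference $f(gX)-gf(X)$ does not depend on $X$, so it equals $\gamma(g)$. Taking $X=g'X_0$ gives $\gamma(gg')=\gamma(g)+g\gamma(g')$.

Finally, consider the second poset of Theorem~\ref{thm:He}. It is connected, it lies in $\cP_K$ by maximality, and it contains $gX_0$ for all $g\in G_K^0$. The function $f-1\otimes h$ is constant on it, which gives the formula.
\end{proof}

\section{Two constructions}\label{sec:constr}

\subsection{A superrigid sextic fibration with rational total space}

Sextic del Pezzo surfaces of index $6$ are known to be superrigid, with abelian birational group; see \cite{Is} and \cite{KY}. We need one whose function field is purely transcendental over $\CC$.

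\begin{construction}\label{con:sextic}
Let $n\ge4$. Let $S_0\subset(\PP^1)^3$ be the closure of the torus $T_0=\{w_1w_2w_3=1\}$. It is the del Pezzo surface of degree $6$. Consider the following automorphisms of $S_0$:
\begin{itemize}
\item the cyclic permutation $\rho$ of the coordinates;
\item the inversion $\iota:w_j\mapsto w_j^{-1}$;
\item the translation $\omega$ by $(\zeta,\zeta,\zeta)$, where $\zeta$ is a primitive cube root of unity;
\item the translations by the $2$-torsion subgroup $T_0[2]$.
\end{itemize}
They generate the group
\[
\Gamma=\langle T_0[2],\rho\rangle\times\langle\omega,\iota\rangle\cong A_4\times S_3.
\]
Let $\Gamma$ act on $B'=\PP^1\times\PP^1\times\PP^{n-4}$, through a faithful action of $A_4$ on the first factor and of $S_3$ on the second. Put
\[
K'=\CC(B'),\qquad K=(K')^\Gamma,\qquad S=(S_0)_{K'}/\Gamma,
\]
where $\Gamma$ acts diagonally. Then $S$ is a sextic del Pezzo surface over $K$. It has Picard number $1$, since $\Gamma$ permutes the six lines transitively. The torus $T=\Aut^0(S)$ satisfies $T(K)=T_0(K')^\Gamma$, where $\Gamma$ acts on $K'$ and, by conjugation, on $T_0$.
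\end{construction}

\begin{lemma}\label{lem:rational}
The field $K(S)=\CC(S_0\times B')^\Gamma$ is purely transcendental of degree $n$ over $\CC$.
\end{lemma}

\begin{proof}
We use a standard consequence of Hilbert's Theorem 90. If a finite group acts faithfully on a variety $Y$ and linearly on a vector space $U$, then the field of invariants of $Y\times\PP(U)$ is purely transcendental over that of $Y$.

The action of $S_3$ on $\PP^1$ comes from a linear representation. So it is enough to show that $\bigl((S_0/S_3)\times\PP^1\bigr)/A_4$ is rational. The invariants of $\omega$ are generated by
\[
y_1=w_2/w_3,\qquad y_2=w_3/w_1,\qquad y_3=w_1/w_2,
\]
whose product is $1$. The invariants of $S_3$ are generated by the three functions $y_j+y_j^{-1}$. Put $z_j=y_j-y_j^{-1}$. The ratios of the $z_j$ are $S_3$-invariant. Direct expansion gives
\[
y_1+y_1^{-1}=\frac{z_1^2-z_2^2-z_3^2}{z_2z_3},
\]
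and likewise for the cyclic permutations. Hence $(z_1:z_2:z_3)$ is a birational map $S_0/S_3\dashrightarrow\PP^2$. The group $A_4$ acts linearly on the $z_j$, by signs and cyclic permutations. The field in question is therefore purely transcendental over $\CC(\PP^1)^{A_4}$, which is rational.
\end{proof}

From now on we identify $K(S)$ with $L$.

\begin{lemma}\label{lem:rigid}
Every closed point of $S$ has degree divisible by $6$. The field $K$ is a maximal base field. The group $G_K$ acts on $S$ by semilinear automorphisms, and $G_K^0=T(K)$.
\end{lemma}

\begin{proof}
Put $\Gamma_3=\langle\rho,\omega\rangle$ and $\Gamma_2=\langle\varepsilon,\iota\rangle$, where $1\ne\varepsilon\in T_0[2]$. The three fixed points of $\rho$ are permuted freely by $\omega$. The four fixed points of $\iota$ are permuted freely by $\varepsilon$. So neither group has a fixed point on $S_0$.

Let $p\in\{2,3\}$. We use the fixed point method of Koll\'ar and Szab\'o \cite[Appendix]{RY}. Choose coordinates $s,t$ on the first two factors of $B'$ in which $\Gamma_p\cong\mu_p\times\mu_p$ acts by scaling. Let $k_1$ be an algebraic closure of $\CC(\PP^{n-4})$. Then $K\subset k_1((s^p))((t^p))$. A closed point of $S$ of degree prime to $p$ would give a point over $k_1((s^{p/e}))((t^{p/e}))$, for some $e$ prime to $p$. Such a point is a $\Gamma_p$-equivariant map
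\[
\operatorname{Spec}k_1((s^{1/e}))((t^{1/e}))\to S_0.
\]
Since $\Gamma_p$ acts trivially on the residue field $k_1$, specialization would give a fixed point of $\Gamma_p$. This proves the first assertion.

A mobile linear system in $|-jK_S|$ has self-intersection $6j^2$. By the first assertion, it has multiplicity at most $j$ at every point. The Noether--Fano inequality \cite{Is} then shows that every birational map over $K$ from $S$ to a Mori fibre space is an isomorphism. Hence $G_K$ acts biregularly and $G_K^0=\Aut_K(S)$. Also, $S$ is not birational to a conic bundle, so no base field strictly contains $K$. An MMP over a projective model of $K$ yields a central model whose base field contains $K$. Thus $K$ is a maximal base field.

An element of $\Aut_K(S)$ acts on the hexagon of lines. It commutes with the Galois action, whose image is the full rotation group, so it is a rotation. If this rotation were nontrivial, some power of the element would induce a rotation of order $2$ or $3$. That power would have exactly $4$ or $3$ geometric fixed points, contrary to the first assertion. Hence $\Aut_K(S)=T(K)$.
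\end{proof}

\begin{construction}\label{con:split}
Put $m=n-2$ and identify $K'$ with $\CC(\PP^m)=\CC(x_1,\dots,x_m)$. Let $b_i'=\{\varphi_i=0\}$, $i\in I$, be hypersurfaces as in Lemma~\ref{lem:hyp}, with $\varphi_i\in\CC[x_1,\dots,x_m]$. Take the degree $d$ so large that:
\begin{enumerate}
\item $d-m+1>N(n)$;
\item no nontrivial element of $\Gamma$ fixes an irreducible hypersurface of degree $d$ pointwise;
\item $K$ is generated over $\CC$ by ratios of polynomials of degree at most $d-m-1$.
\end{enumerate}
Since $\Bir(b_i')=1$, condition (2) shows that the stabilizer of $b_i'$ in $\Gamma$ is trivial. The divisor $b_i$ of $K$ below $b_i'$ therefore splits completely in $K'$. It is birational to $b_i'$, and so it is large.
\end{construction}

The next lemma uses Castelnuovo's classical method of adjoint forms.

\begin{lemma}\label{lem:stab}
The stabilizer of $b_i$ in $G_K$ is $T(K)$.
\end{lemma}

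\begin{proof}
By Lemma~\ref{lem:rigid}, it suffices to show that a $\CC$-automorphism $\sigma$ of $K$ preserving $b_i$ is the identity. Let $B$ be a smooth projective model of $K$ on which $b_i$ is a smooth divisor. The pair $(B,b_i)$ is canonical. So the space of rational $m$-forms $\Omega=H^0(B,K_B+b_i)$ does not depend on $B$, and $\sigma$ preserves it. The residue along $b_i$ is injective on $\Omega$, because $B$ is unirational. Since $\sigma$ acts trivially on $\CC(b_i)$, it acts trivially on $\Omega$.

For a nonzero polynomial $P$ of degree at most $d-m-1$, put
\[
\eta_P=\sum_{g\in\Gamma}g^*\Bigl(\frac{P}{\varphi_i}\,dx_1\wedge\dots\wedge dx_m\Bigr).
\]
This is a rational form on $B$. On a sufficiently high smooth model of $K'$, each summand has a simple pole along one conjugate of $b_i'$ and no other pole. These conjugates are distinct and unramified over $b_i$. A pole of a top form persists along every divisor of a cover that dominates it. Hence $0\ne\eta_P\in\Omega$.

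If $u=P/Q$ is one of the generators in condition (3), then $\eta_P=u\,\eta_Q$. It follows that $\sigma(u)=u$.
\end{proof}

\subsection{The trees of the trivial conic bundle}

\begin{construction}\label{con:tree}
Let $n\ge3$. Now let $K=\CC(x_1,\dots,x_{n-1})$ and $L=K(y)$. This is the base field of $X_0=\PP^{n-1}\times\PP^1/\PP^{n-1}$, and it is maximal for reasons of dimension. Let $b_i=\{\varphi_i=0\}\subset\PP^{n-1}$, $i\in I$, be large hypersurfaces as in Lemma~\ref{lem:hyp}, and put $F_i=\CC(b_i)$. Let $\mathcal B$ be the set of divisors of $K$ whose residue field is $\CC$-isomorphic to some $F_i$. Both the index $i$ and the isomorphism are unique.

For $b\in\mathcal B$, let $\mathcal T_b$ be the Bruhat--Tits tree of $\PGL_2(K)$ at $b$ \cite[II.1]{Se}. Its vertices are the smooth models of $\PP^1_K$ over the valuation ring of $b$. We identify them with their special fibres, which are divisors of $L$. Its edges are the regular models whose special fibre consists of two lines, defined over $\CC(b)$, meeting in a node. Let $M$ be the $G_K$-module of oriented $1$-chains on $\bigsqcup_{b\in\mathcal B}\mathcal T_b$. We write $[v,v']\in M$ for the path from $v$ to $v'$.

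Let $X\in\cP_K$. It is terminal, hence regular over the generic point of $b$. Its fibre there is a conic with a smooth rational point. So $D_b(X)=\{v,v'\}$, where either $v=v'$ is a vertex, or $v$ and $v'$ are the ends of an edge. Write $D_b(X_0)=\{o_b\}$, and put
\[
h(X)=\sum_{b\in\mathcal B}\bigl([o_b,v]+[o_b,v']\bigr).
\]
The sum is finite. Condition (E2) is clear, and (E1) holds because differences of values of $h$ do not involve the $o_b$. Theorem~\ref{thm:ext} gives a cocycle
\[
\gamma:G\to\widetilde M=\Ind_{G_K}^GM.
\]
Here $\widetilde M$ is the module of oriented $1$-chains on the disjoint union of all $G$-translates of the trees.
\end{construction}

\begin{construction}[The $2$-cocycle]\label{con:kappa}
Let $e=(v,v')$ be an oriented edge of any of these trees, with residue field $F_i$. Let $T_v$ and $T_{v'}$ be the tangent lines of the two components at the node. Put $\ell_e=T_v\otimes T_{v'}^{-1}$, a one-dimensional vector space over $F_i$. The opposite edge $\bar e$ gives the dual line. Choose generators $\xi_e\in\ell_e$ with $\xi_{\bar e}=\xi_e^{-1}$.

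An element $g\in G$ induces a map $\ell_e\to\ell_{ge}$, which is $F_i$-linear because $\Bir(b_i)=1$. Write $g\xi_e=\theta(g,e)\,\xi_{ge}$. Since $\theta(g,\bar e)=\theta(g,e)^{-1}$, we can extend $\theta(g,-)$ to a homomorphism from $\widetilde M$ to $\Phi=\bigoplus_{i\in I}F_i^*$. It satisfies $\theta(gg',z)=\theta(g,g'z)\,\theta(g',z)$. Define
\[
\kappa(g,g')=\theta\bigl(g,\gamma(g')\bigr).
\]
Then
\[
\kappa(g,g'g'')\,\kappa(g',g'')
=\theta(g,\gamma(g'))\,\theta(g,g'\gamma(g''))\,\theta(g',\gamma(g''))
=\kappa(g,g')\,\kappa(gg',g'').
\]
So $\kappa$ is a $2$-cocycle of $G$ with values in the trivial module $\Phi$.
\end{construction}

Embed $K^*$ in $G_K^0$ by letting $t$ act as $(x,y)\mapsto(x,t(x)y)$. Choose a uniformizer $\pi_b$ for each $b\in\mathcal B$, with $\pi_{b_i}=\varphi_i$. For $s\in K^*$, let $r_b(s)\in\CC(b)^*\subset\Phi$ be the residue of $s\,\pi_b^{-\ord_b s}$.

\begin{proposition}\label{prop:symbol}
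For a suitable choice of the generators $\xi_e$, we have
\[
\kappa(s,t)=\prod_{b\in\mathcal B}r_b(s)^{4\ord_b t}\qquad(s,t\in K^*).
\]
In the corresponding central extension of $G$, the commutator pairing on $K^*$ is thus the product over $\mathcal B$ of the fourth powers of the tame symbols.
\end{proposition}

\begin{proof}
Fix $b$ and write $\pi=\pi_b$. Let $v_j$ be the vertex on which $y/\pi^j$ is a coordinate, so that $v_0=o_b$. Let $e_j=(v_j,v_{j+1})$. At the node of $e_j$, the functions $y/\pi^j$ and $\pi^{j+1}/y$ are local coordinates on the two components. Define $\xi_{e_j}$ by their dual tangent vectors.

An element $s$ of order $a$ maps $e_j$ to $e_{j+a}$. It multiplies the two tangent vectors by $r_b(s)$ and $r_b(s)^{-1}$. Hence $\theta(s,e_j)=r_b(s)^2$. By Theorem~\ref{thm:ext}, $\gamma(t)$ lies in $1\otimes M$, and its component in $\mathcal T_b$ is $2[v_0,v_{\ord_bt}]$. The formula follows.
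\end{proof}

\section{Proof of the main theorems in higher rank}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
We use Constructions~\ref{con:sextic} and~\ref{con:split}.

Let $X\in\cP_K$ and $E\in D_{b_i}(X)$. Normalize the valuation of $E$ so that it extends $\ord_{b_i}$. Since $b_i$ splits completely, this valuation has a unique extension $v_E$ to $L\otimes_KK'=K'(S_0)$ which restricts to $\ord_{b_i'}$ on $K'$. Put
\[
\tau_i(X)=\max_{E\in D_{b_i}(X)}\lfloor v_E(w_1)\rfloor .
\]
An element $t\in T(K)\subset T_0(K')$ multiplies $w_1$ by $w_1(t)\in K'^*$. Therefore
\begin{equation}\label{eq:shift}
\tau_i(tX)=\tau_i(X)+\ord_{b_i'}w_1(t).
\end{equation}

The $b_i$ are pairwise non-birational, so their $G_K$-orbits are disjoint. For $b=gb_i$ with $g\in G_K$, and for $X,X'\in\cP_K$, put
\[
\delta_b(X',X)=\tau_i(g^{-1}X')-\tau_i(g^{-1}X).
\]
By Lemma~\ref{lem:stab} and \eqref{eq:shift}, this does not depend on the choice of $g$. Let $M=\ZZ^{(I)}$ be the trivial module with basis $(\mathbf e_i)$, and define
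\[
h(X)=\sum_{i\in I}\ \sum_{b\in G_Kb_i}\delta_b(X,X_0)\,\mathbf e_i
\]
for a fixed $X_0\in\cP_K$. We have $\delta_b(X',X)=0$ whenever $D_b(X')=D_b(X)$. So the sum is finite and (E2) holds. Condition (E1) follows from $\delta_{gb}(gX',gX)=\delta_b(X',X)$.

Compose the cocycle of Theorem~\ref{thm:ext} with the map $\Ind_{G_K}^GM\to M$, $g\otimes z\mapsto z$. The result is a homomorphism $\chi:G\to\ZZ^{(I)}$ with $\chi(t)=h(tX_0)$ for $t\in T(K)$.

For $j\in I$, consider the norm
\[
t_j=\prod_{g\in\Gamma}g\cdot(\varphi_j,1,\varphi_j^{-1})\in T_0(K')^\Gamma=T(K).
\]
A divisor of $K'$ which is not uniruled is a hypersurface of $\PP^m$, other than the hyperplane at infinity. So $b_j'$ is the only such divisor at which $\varphi_j$ has nonzero order.

Let $b=gb_i$ be different from $b_j$. Then all characters of $T$ take unit values on $t_j$ at the places above $b$. By Lemma~\ref{lem:rigid}, $g$ induces a semilinear automorphism of $T$. So all characters take unit values on $g^{-1}t_jg$ at the places above $b_i$. By \eqref{eq:shift}, $\delta_b(t_jX_0,X_0)=0$.

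At $b_j'$, only the factor of $t_j$ indexed by the identity has nonzero order, because the stabilizer of $b_j'$ in $\Gamma$ is trivial. So $\delta_{b_j}(t_jX_0,X_0)=1$, and $\chi(t_j)=\mathbf e_j$.

The $t_j$ commute, so $\mathbf e_j\mapsto t_j$ is a section of $\chi$. Consequently $H_i(\ZZ^{(I)},\ZZ)=\bigwedge^i\ZZ^{(I)}$ is a direct summand of $H_i(G,\ZZ)$. For $i\ge1$ it is free of rank $\cc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Write the degree as $2r$, and use Constructions~\ref{con:tree} and~\ref{con:kappa}. Partition $I$ into $\cc$ ordered $r$-tuples $J=(i_1,\dots,i_r)$. Put $u_a=x_1-a$ for $1\le a\le r$. The function $x_1$ is nonconstant on each $b_i$. So for $i=i_a$ we can choose a divisorial valuation $\nu_i$ of $F_i$ with $\nu_i(u_a)>0$. Then $\nu_i(u_{a'})=0$ for $a'\ne a$.

Let $\kappa_i$ be the $i$-th component of $\kappa$, and put $\omega_i=\nu_i\circ\kappa_i$. Consider the cup products
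\[
\omega_J=\omega_{i_1}\cup\omega_{i_2}\cup\dots\cup\omega_{i_r}\in H^{2r}(G,\ZZ),\qquad
\kappa_J=\kappa_{i_1}\cup\omega_{i_2}\cup\dots\cup\omega_{i_r}\in H^{2r}(G,F_{i_1}^*).
\]
Each value of $\kappa$ has finite support. So the $\omega_J$ together define a homomorphism
\[
\Psi:H_{2r}(G,\ZZ)\to\bigoplus_J\ZZ.
\]

Let $A\subset K^*$ be generated by $\CC^*$, the $u_a$ and the $\varphi_i$. The only divisors in $\mathcal B$ at which an element of $A$ can have nonzero order are the $b_i$. By Proposition~\ref{prop:symbol}, the restriction of $\kappa_i$ to $A$ is the cup product of the homomorphisms $r_{b_i}^4$ and $\ord_{b_i}$. Consider the cycles
\[
z_J=u_1\wedge\varphi_{i_1}\wedge\dots\wedge u_r\wedge\varphi_{i_r}\in H_{2r}(A,\ZZ).
\]
We have $\ord_{b_i}u_a=0$ and $\ord_{b_i}\varphi_j=\delta_{ij}$. Lemma~\ref{lem:cup} gives
\[
\langle\omega_J,z_J\rangle=\pm4^r\prod_{a=1}^r\nu_{i_a}(u_a)\ne0,
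\qquad\langle\omega_J,z_{J'}\rangle=0\quad(J'\ne J).
\]
The image of $\Psi$ is thus free of rank $\cc$, and it splits off from $H_{2r}(G,\ZZ)$.

For $c\in\CC^*$, let $z_J(c)$ be the cycle obtained from $z_J$ by replacing $u_1$ with $c$. The same computation shows that $\langle\kappa_J,z_J(c)\rangle$ is a fixed nonzero power of $c$, and that $\langle\kappa_J,z_{J'}(c)\rangle=1$ for $J'\ne J$. Let $D$ be the image of the homomorphism
\[
\bigoplus_J\CC^*\to H_{2r}(G,\ZZ),\qquad(c_J)\mapsto\sum_Jz_J(c_J).
\]
It is divisible, of cardinality at most $\cc$. It maps onto $\bigoplus_J\CC^*$, and its torsion maps onto the torsion. By the classification of divisible groups, $D\cong(\CC^*)^{(\cc)}$. Being divisible, $D$ lies in $\ker\Psi$ and is a direct summand of it.
\end{proof}

\section{The homology in dimension 2}\label{sec:plane}

\begin{convention}
In this section $k$ is algebraically closed, of any characteristic, and $G=\Cr_2(k)$. A \emph{marked surface} is a smooth projective model of $k(\PP^2)$. A \emph{pencil} is a rational fibration over $\PP^1$ with generic fibre $\PP^1$, up to automorphisms of the base. For the standard facts on del Pezzo surfaces, see \cite{De}.
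\end{convention}

\subsection{The complex of del Pezzo surfaces}

We use a smaller version of He's complex, in which all conic bundles over one pencil are replaced by one vertex. Related complexes of dimension $2$ appear in \cite{Wr} and \cite{LZ}.

\begin{construction}
Let $\cQ$ be the set of marked del Pezzo surfaces and pencils. Write $x\le S$ if the surface or pencil $x$ is given by a morphism from the del Pezzo surface $S$. Put
\[
\Delta_S=\{C\in\Nef(S)\mid-K_S\cdot C=1\},
\]
a polytope of dimension $9-K_S^2$. For a pencil $x$ with fibre class $f$, let $\Delta_x$ be the point $f/2$. Every nef class on $S$ is semi-ample, so pull-back identifies the faces of $\Delta_S$ with the $\Delta_x$ for $x\le S$. The polytopes glue to a regular CW complex $\cX$ of dimension $8$, with face poset $\cQ$ and an action of $G$. An orientation of $\Delta_S$ is the same as an orientation of $\Pic(S)_{\mathbb R}$.

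For a marked surface $W$, let $\cQ(W)$ be the set of $x\in\cQ$ given by a morphism from $W$, and let $\cX(W)$ be the corresponding subcomplex. We view its cells inside $\Nef(W)$.
\end{construction}

The following proof adapts the geography argument of \cite{He} to arbitrary characteristic.

\begin{proposition}\label{prop:contr}
Each $\cX(W)$ is contractible. Hence so is their filtered union $\cX$.
\end{proposition}

\begin{proof}
Let $D$ be an ample $\mathbb R$-class on $W$, and let $t>0$ be least with $K_W+tD$ pseudo-effective. The $(K_W+tD)$-MMP contracts $(-1)$-curves. It ends on a surface $S$ where $D_S$ is ample and $K_S+tD_S$ is nef but not big. If this class is zero, then $S$ is del Pezzo, and we put $\mu(D)=S$. Otherwise it is a positive multiple of the fibre class of a pencil, which we call $\mu(D)$.

The class $K_W+tD$ is the pull-back of $K_S+tD_S$ plus a positive combination of all exceptional curves. Therefore $\Delta_{\mu(D)}$ is exactly the set where $C\mapsto D\cdot C$ attains its minimum on $\{C\in\Nef(W)\mid-K_W\cdot C=1\}$. In particular, the set
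\[
U_x=\{D\text{ ample}\mid\mu(D)\ge x\}
\]
is convex for each $x\in\cQ(W)$.

It is also nonempty. If $x=S$ is a surface, put $H=-K_S$. If $x$ is a pencil, let $S$ be a relatively minimal model of $W$ over it, and put $H=-K_S+af$ with $a\gg0$. Let $\pi:W\to S$ be the contraction, and let $E$ be an effective exceptional divisor with $-E$ relatively ample. For small $\epsilon>0$, the class $D=\pi^*H-\epsilon E$ is ample, and $K_W+D$ is effective and orthogonal to $\Delta_x$. So $D\in U_x$.

Now let $Q\subset\cQ(W)$ be finite. Choose $D_x\in U_x$ for $x\in Q$, and let $P$ be the convex hull of these classes. The vertices of $\Delta_{\mu(D)}$, for $D\in P$, are halves or thirds of integral nef classes of bounded degree. So only finitely many occur. Hence $P$ has a finite polyhedral subdivision such that $\mu$ is constant on open cells and weakly increases on passing to a face. Thus $\mu$ defines a simplicial map $\beta$ from the barycentric subdivision of $P$ to $|\cQ(W)|$.

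Let $\alpha:|Q|\to P$ be affine on simplices, with $\alpha(x)=D_x$. A simplex with least vertex $x$ is mapped by $\alpha$ into $U_x$. So both $\beta\alpha$ and the inclusion map it into the cone $|\cQ(W)_{\ge x}|$. By Lemma~\ref{lem:carrier}, the inclusion of $|Q|$ is homotopic to $\beta\alpha$. This map is null-homotopic, as $P$ is convex. Hence $|\cQ(W)|$ is contractible.
\end{proof}

\begin{lemma}\label{lem:orient}
The surface $\PP^1\times\PP^1$ and the del Pezzo surfaces of degree $7$, $6$, $5$ and $2$ are non-orientable. A general del Pezzo surface of degree $3$ or $1$ is orientable.
\end{lemma}

\begin{proof}
On $\PP^1\times\PP^1$, exchange the factors. In degrees $7$, $6$ and $5$, a projective transformation exchanges two of the blown-up points and fixes the others. In degree $2$, the Geiser involution acts as $-1$ on the lattice $K_S^\perp$ of rank $7$. It exists in characteristic $2$ as well \cite{DM}.

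For $r=6,8$, the Weyl group $W(E_r)$ acts on the irreducible variety of ordered $r$-tuples in general position in $\PP^2$, modulo $\PGL_3$. The stabilizer of a point is the image of the automorphism group of the blow-up. The action is nontrivial, as one sees by exchanging the last two points. Every proper normal subgroup of $W(E_r)$ lies in the kernel of the determinant. So each element of determinant $-1$ has a proper fixed locus.
\end{proof}

\subsection{The relation given by the 27 lines}

The proof of the next proposition is a positivity argument in the spirit of Garland \cite{Ga}.

\begin{proposition}\label{prop:27}
If $k=\overline{\FF}_p$, the cellular boundary map $\partial:C_6\to C_5$ is surjective.
\end{proposition}

\begin{proof}
Let $\psi$ be a linear form on $C_5$ with $\psi\partial=0$. We view it as a $\QQ$-valued function on oriented quartic del Pezzo surfaces, which changes sign with the orientation. We show that $\psi=0$. Fix a finite field $\FF_q\subset k$. The constants in $O(\cdot)$ below are absolute.

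\emph{Step 1: coordinates.} Let
\[
U=\{(t,u)\in(\FF_q\setminus\{0,1\})^2\mid t\ne u\},\qquad|U|=(q-2)(q-3).
\]
For $P\in U$, let $S_P$ be the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, $(1,1)$, $P$, $(\infty,\infty)$, with exceptional classes $e_1,\dots,e_4$ in this order. It is a quartic del Pezzo surface. The two rulings and the $e_j$ form a basis of its Picard group, which orients it. Write $\psi(P)=\psi(S_P)$ and $\|\psi\|^2=\sum_{P\in U}\psi(P)^2$. The group $W(D_5)$ acts on $U$ by changing the basis, and multiplies $\psi$ by the determinant. Hence
\begin{equation}\label{eq:mean}
\sum_{P\in U}\psi(P)=0.
\end{equation}

Let $V\subset U\times U$ be the set of pairs $(P,P')$ such that $P'\ne P$ lies on no line of $S_P$. This set is symmetric, and its complement has $O(q)$ elements in each row and column. Blowing up $P'$ gives a cubic surface with a further class $e_5$, and $W(E_6)$ acts on $V$.

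For each of the $27$ line classes $l$, let $\psi_l$ be the function on $V$ obtained by applying $\psi$ to the contraction of $l$, with its boundary orientation. Fix the overall sign so that $\psi_{e_5}(P,P')=\psi(P)$. Then
\[
\sum_l\psi_l=0,\qquad\psi_{wl}(wv)=\det(w)\,\psi_l(v)\quad(w\in W(E_6),\ v\in V).
\]
Put $\langle\psi_l,\psi_{l'}\rangle=\sum_V\psi_l\psi_{l'}$. This number depends only on whether $l$ and $l'$ are equal, skew or incident. Call its three values $a$, $s$ and $m$. A line is skew to $16$ lines and meets $10$, so
\begin{equation}\label{eq:27}
a+16s+10m=0.
\end{equation}

\emph{Step 2: equal and skew lines.} Counting the pairs in a row of $V$ gives $a=(q^2+O(q))\|\psi\|^2$. Exchanging $e_3$ and $e_5$ shows that $\psi_{e_3}(P,P')=-\psi(P')$. By \eqref{eq:mean},
\[
s=-\sum_V\psi(P)\psi(P')=\sum_{U^2\setminus V}\psi(P)\psi(P')=O(q)\|\psi\|^2.
\]

\emph{Step 3: incident lines.} Let $f$ be the fibre class of the first projection. Let $w$ be the product of the reflections in $e_4-e_5$ and $f-e_4-e_5$. It has determinant $+1$ and sends $e_5$ to the incident line $f-e_5$. Geometrically, it performs the elementary transformations at the fourth and fifth points. For $P=(t,u)$ and $P'=(x,y)$, it is induced by
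\[
(X,Y)\mapsto\Bigl(X,\frac{Y-y}{X-x}\Bigr).
\]
The first coordinates are unchanged, so $\psi_{f-e_5}(P,P')=\psi(t,u')$ with $(t,u')\in U$. Here $u'$ is a cross-ratio of four slopes. Three are the slopes of the lines joining $P'$ to $(0,0)$, $(1,1)$ and $P$, and the fourth is $0$.

Now $S_P$ is also the blow-up of $\PP^2$ at these three points and at the horizontal and vertical points at infinity. As a function of $P'$, the cross-ratio $u'$ is a coordinate on the pencil of conics through the three points and the horizontal point at infinity. This conic bundle on $S_P$ has four singular fibres, all defined over $\FF_q$. So it has $q-3$ smooth fibres over $\FF_q$. Each of them has between $q-7$ and $q+1$ rational points outside the lines.

There are exactly $q-3$ values $u'$ with $(t,u')\in U$. For $q>7$, each of them is therefore attained $q+O(1)$ times. It follows that
\[
m=\sum_{t,u,u'}\bigl(q+O(1)\bigr)\psi(t,u)\psi(t,u')
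=q\sum_t\Bigl(\sum_u\psi(t,u)\Bigr)^2+O(q)\|\psi\|^2,
\]
where the error is estimated by the Cauchy--Schwarz inequality. The first term is nonnegative.

\emph{Step 4.} Equation \eqref{eq:27} now gives $0\ge(q^2-O(q))\|\psi\|^2$. So $\psi$ vanishes on $U$ for all large $q$. Every quartic del Pezzo surface over $k$ is some $S_P$ for arbitrarily large $q$. Hence $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Fp}]
The stabilizer of $\Delta_S$ is $\Aut(S)$. It is the group of $\overline{\FF}_p$-points of a linear algebraic group, so it is locally finite. The stabilizer of a pencil is the de Jonqui\`eres group $\PGL_2(k(t))\rtimes\PGL_2(k)$. It is rationally acyclic by Corollary~\ref{cor:harder}.

By Proposition~\ref{prop:contr} and Lemma~\ref{lem:ss}, $H_*(G,\QQ)$ is the homology of the coinvariants of the cellular chain complex of $\cX$. These have one generator for each orbit of cells whose stabilizer preserves the orientation.

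In degree $0$ there are two generators, $\PP^2$ and a pencil. In degree $1$ there is one, the blow-up of $\PP^2$ at a point, and it joins them. By Lemma~\ref{lem:orient} there are none in degrees $2$, $3$, $4$ and $7$. The remaining terms are $C_8$ and $\partial:C_6\to C_5$, and $\partial$ is surjective by Proposition~\ref{prop:27}.

All these spaces have countable dimension. The space $C_8$ is infinite-dimensional by Lemma~\ref{lem:orient}. The same lemma shows that the set $V$ of the last proof yields at least $cq^4$ isomorphism classes of orientable cubic surfaces, for a constant $c>0$ and all large $q$. Their boundaries lie in a space of dimension at most $|U|<q^2$. Hence $\ker\partial$ is infinite-dimensional.
\end{proof}

\subsection{Classes of degree 8 over the complex numbers}

\begin{proof}[Proof of Proposition~\ref{prop:plane}(1)]
Let $Z_8$ be the free abelian group in the statement, with an orientation chosen for each surface. It is the quotient of $C_8(\cX,\ZZ)_G$ by its torsion. Lemma~\ref{lem:ss} gives a map $H_8(G,\ZZ)\to Z_8$, and it suffices to show that this map is onto.

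Let $S$ be a del Pezzo surface of degree $1$, and let $W$ be its blow-up at the base point of $|-K_S|$. This is a rational elliptic surface with irreducible fibres. Its Mordell--Weil group $A\subset G$ is isomorphic to $\ZZ^8$, and it acts simply transitively on the $(-1)$-curves \cite{Sh}.

The group $A$ acts freely on the cells of $\cX(W)$. Indeed, suppose that $a\in A$ preserves a cell with barycentre $C$. Then $a$ fixes $C-K_W$, which has positive square. By the Hodge index theorem, $a$ has finite order on $\Pic(W)$, so $a=1$.

By Proposition~\ref{prop:contr}, $\cX(W)/A$ is a classifying space for $A$ of dimension $8$. The $8$-cells of $\cX(W)$ correspond to the $(-1)$-curves. So the quotient has exactly one $8$-cell, namely $\Delta_S$. Since $H_8(A,\ZZ)=\ZZ$, this cell is a cycle and generates $H_8(A,\ZZ)$. By naturality, the fundamental class of $A$ maps to $\pm[S]\in Z_8$ when $S$ is orientable.
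\end{proof}

\subsection{The Schur multiplier}\label{sec:schur}

Let $\sigma=[yz:xz:xy]$ and $h=[z-x:z-y:z]$. Let $D$ and $S_3$ be the diagonal and permutation subgroups of $\PGL_3(\CC)$.

\begin{theorem}[\cite{UZ}]\label{thm:UZ}
The group $\Cr_2(\CC)$ is generated by the group $\PGL_3(\CC)$ and $\sigma$, subject only to the further relations
\[
\sigma^2=1,\qquad\sigma\tau=\tau\sigma\ \ (\tau\in S_3),\qquad\sigma d\sigma d=1\ \ (d\in D),\qquad(\sigma h)^3=1.
\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:plane}(2)]
We have $H^2(G,\QQ/\ZZ)=\operatorname{Hom}(H_2(G,\ZZ),\QQ/\ZZ)$. So it suffices to split every central extension $\widetilde G$ of $G$ by $\QQ/\ZZ$. We write the kernel multiplicatively. For commuting $g,g'\in G$, let $\langle g,g'\rangle$ be the commutator of their lifts. This pairing is bimultiplicative and invariant under conjugation.

\emph{Step 1: splitting over $\PGL_3$.} Identify $D$ with $(\CC^*)^2$. Monomial maps permute its primitive cocharacters $\lambda$ transitively. So $c(a,b)=\langle\lambda(a),\lambda(b)\rangle$ does not depend on $\lambda$. Expanding
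\[
\langle(a,a),(b,b)\rangle\,\langle(a,a^{-1}),(b,b^{-1})\rangle
\]
gives $c^2=c^4$. Since $\CC^*$ is divisible, $c=1$. By Theorem~\ref{thm:K2}, the map $\SL_3(\CC)\to G$ lifts to a homomorphism $s$ into $\widetilde G$.

The centre of $\SL_3(\CC)$ is generated by the commutator of $\delta=\operatorname{diag}(1,\zeta,\zeta^2)$ and a cyclic permutation $\rho$, where $\zeta$ is a primitive cube root of unity. Its image under $s$ is $\langle\delta,\rho\rangle$, of order dividing $3$. As in \cite{He}, we kill it using $\sigma$. Conjugation by $\sigma$ inverts $\delta$ and fixes $\rho$, so $\langle\delta,\rho\rangle^2=1$. Hence $\langle\delta,\rho\rangle=1$, and $s$ descends to $\PGL_3(\CC)$.

\emph{Step 2: lifting the relations.} Since $\QQ/\ZZ$ is divisible, $\sigma$ has a lift $\tilde\sigma$ with $\tilde\sigma^2=1$.

Let $\tau$ be the transposition $(x,y)\mapsto(y,x)$ of the affine coordinates. In the coordinates $\frac{x-1}{x+1}$ and $\frac{y-1}{y+1}$, both $\sigma$ and $\tau$ are linear. By Step 1, $\langle\sigma,\tau\rangle=1$. The same then holds for all transpositions, so $\tilde\sigma$ commutes with $s(S_3)$.

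The map $d\mapsto\tilde\sigma s(d)\tilde\sigma s(d)$ is an $S_3$-invariant homomorphism $D\to\QQ/\ZZ$. The product of the three conjugates of $d$ under $\langle\rho\rangle$ is trivial. So this homomorphism is killed by $3$, and it is trivial because $D$ is divisible.

Finally, $z=(\tilde\sigma s(h))^3$ is central. Both $\tilde\sigma$ and $s(h)$ are involutions, so $z$ is conjugate to its inverse, and $z^2=1$. Replacing $\tilde\sigma$ by $z\tilde\sigma$ makes the last relation hold and preserves the others. By Theorem~\ref{thm:UZ}, the extension splits.
\end{proof}

\begin{remark}
The last step of the computation in \cite{He} considers a Klein four-group acting on the conic bundle denoted there by $S_{g,2}$. It is taken to act in the same way on the two models $\PP^1\times\PP^1$ under $S_{g,2}$. These models differ by $(x,y)\mapsto(xy,y)$, which turns the involution $(x,-y)$ into $(-x,-y)$. The two contributions to the differential $d^2$ therefore do not cancel, and the remaining class of order $2$ is killed.
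\end{remark}

\appendix
\section{List of results in topology and group homology}

\begin{lemma}[Carrier lemma, {\cite[Lemma 10.1]{Bj}}]\label{lem:carrier}
Assign to each simplex of a simplicial complex a contractible subcomplex of another complex, compatibly with inclusions. Any two continuous maps that send each simplex into its assigned subcomplex are homotopic.
\end{lemma}

\begin{lemma}[{cf.\ \cite[Chapter V]{Br}}]\label{lem:cup}
Let $A$ be an abelian group, and let $a_1\wedge\dots\wedge a_j\in H_j(A,\ZZ)$ be a Pontryagin product. Let $\chi_1:A\to B$ and $\chi_2,\dots,\chi_j:A\to\ZZ$ be homomorphisms, with $B$ abelian. Then
\[
\langle\chi_1\cup\dots\cup\chi_j,\ a_1\wedge\dots\wedge a_j\rangle=\pm\det\bigl(\chi_l(a_{l'})\bigr)\in B.
\]
\end{lemma}

\begin{lemma}[{cf.\ \cite[VII.7]{Br}}]\label{lem:ss}
Let a group $G$ act on a contractible CW complex $\cX$, permuting its cells. There are natural maps $H_i(G,\ZZ)\to H_i(C_*(\cX,\ZZ)_G)$. They become isomorphisms over $\QQ$ if, for each cell, the homology of its stabilizer with coefficients in the rational orientation module vanishes in positive degrees. This vanishing holds for a locally finite stabilizer.
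\end{lemma}

\begin{theorem}[\cite{Ha}]
Let $\mathcal O_\Sigma$ be the ring of $\Sigma$-integers of a global function field, where $\Sigma$ is a finite nonempty set of places. Then $H_i(\SL_2(\mathcal O_\Sigma),\QQ)=0$ for $i\ne0,|\Sigma|$.
\end{theorem}

\begin{corollary}\label{cor:harder}
For $k=\overline{\FF}_p$, the group $\PGL_2(k(t))\rtimes\PGL_2(k)$ is rationally acyclic.
\end{corollary}

\begin{proof}
The group $\SL_2(k(t))$ is a filtered union of groups $\SL_2(\mathcal O_\Sigma)$ with $|\Sigma|\to\infty$, so it is rationally acyclic. The kernel and cokernel of $\SL_2(k(t))\to\PGL_2(k(t))$ are locally finite, and so is $\PGL_2(k)$. Apply the Lyndon--Hochschild--Serre spectral sequence.
\end{proof}

\begin{theorem}[Steinberg, Matsumoto; see \cite{Mi}]\label{thm:K2}
The Schur multiplier of the perfect group $\SL_3(\CC)$ is generated by the bimultiplicative symbols $\{a,b\}$, for $a,b\in\CC^*$. In the universal central extension, lifts of $\operatorname{diag}(a,a^{-1},1)$ and $\operatorname{diag}(b,b^{-1},1)$ have commutator $\{a,b\}^2$. Since $\CC^*$ is divisible, a central extension of $\SL_3(\CC)$ splits if all such lifts commute in it.
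\end{theorem}

\end{document}
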